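\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frn}{\mathfrak n}
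\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Fl}{\mathit{Fl}}
\newcommand{\Fil}{\mathit{Fil}}

\begin{document}
\title[CM motives and Andr\'e--Oort]{CM motives and the Andr\'e--Oort conjecture \\ for variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a smooth projective family of complex varieties. Klingler conjectured that the fibres with complex multiplication can be Zariski dense only if the period map dominates a Shimura variety. We prove this for fibres whose complex multiplication is induced by algebraic, or more generally motivated, correspondences. Hence, for variations of geometric origin, Klingler's conjecture is a consequence of the Hodge conjecture. The proof uses the recent zero-free half-plane for Dedekind zeta functions.
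\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a smooth irreducible complex quasi-projective variety, and $V$ a polarizable variation of rational Hodge structure on $S$ which admits an integral lattice. The basic example is the cohomology of the fibres of a smooth projective morphism. One calls $s \in S$ a CM point if the Mumford--Tate group of $V_s$ is a torus. Equivalently, the Hodge endomorphisms of $V_s$ contain a commutative semisimple $\bQ$-algebra whose dimension is the rank of $V$. Our subject is the distribution of those points.

Stating the problem takes only a little terminology. At a very general point, the Mumford--Tate group is a fixed reductive group $G$. After passing to a finite \'etale cover of $S$, one has a period map
\begin{equation} \label{eq:period-map}
S \longrightarrow \Gamma \backslash D,
\end{equation}
where $D$ is a $G(\bR)^+$-orbit of Hodge structures and $\Gamma$ is an arithmetic group. Say that a weight zero Hodge structure is {\em Hermitian} if it involves only the types
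\begin{equation}
(-1,1), \;\; (0,0), \;\; (1,-1).
\end{equation}
When $\Lie(G)$ is Hermitian, $\Gamma \backslash D$ is a connected Shimura variety. In all other cases, Griffiths transversality forces the image of \eqref{eq:period-map} to have positive codimension, and one expects it to contain few CM points.

\begin{conjecture}[{Klingler \cite[Conjecture 5.3]{klingler}}] \label{th:conjecture}
Suppose that the CM points are Zariski dense in $S$. Then $\Lie(G)$ is Hermitian, and \eqref{eq:period-map} is a dominant morphism to a connected Shimura variety.
\end{conjecture}

\begin{example} \label{th:dwork}
Take the Dwork family of hypersurfaces in $\bP^{N-1}$,
\begin{equation} \label{eq:dwork}
x_1^N + \cdots + x_N^N = N \psi\, x_1 \cdots x_N, \qquad \psi^N \neq 1.
\end{equation}
Let $V$ be the part of the primitive cohomology which is invariant under the diagonal symmetries of the family. The Fermat point $\psi = 0$ is always a CM point. For $N = 3,4$ the period map goes to a modular curve, and there are infinitely many others. For $N \geq 5$ the conjecture predicts finitely many. Scarcity of this kind for Calabi--Yau manifolds was suggested by Gukov and Vafa \cite{gukov-vafa}; see also \cite[Chapter VIII]{ggk}.
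\end{example}

Two parts of this picture have been established.
\begin{itemize} \itemsep.5em
\item If one already knows that $\Lie(G)$ is Hermitian, the statement is the classical Andr\'e--Oort conjecture. That was proved by Pila, Shankar and Tsimerman \cite{pst}, following Tsimerman's work on $\mathcal A_g$ \cite{tsimerman18}.

\item For general variations, Chen \cite{chen}, Richard--Ullmo \cite{richard-ullmo} and Baldi--Klingler--Ullmo \cite{bku} control special subvarieties whose period image has positive dimension. Those results do not apply to isolated CM points.
\end{itemize}

There are two obstacles to going further. The first is that a Galois conjugate of a CM point is not known to be a CM point; this would follow from the Hodge conjecture. The second remains even if one grants the Hodge conjecture: one needs the Galois orbits to be large, and the existing bounds concern points of Shimura varieties. We deal with the first obstacle by asking that the endomorphisms come from geometry, and then overcome the second. The appropriate notion is that of a motivated correspondence \cite{andre96}, which includes all algebraic correspondences (see Section \ref{sec:motives}).

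\begin{definition} \label{th:motivic}
(i) A {\em motivic variation} is the image $V$ of a flat projector on $R^if_*\bQ(j)$ which is motivated at every point. Here $f: X \rightarrow S$ is a smooth projective morphism of pure relative dimension.

(ii) We call $s$ a {\em motivic CM point} if the motivated endomorphisms of $V_s$ contain a commutative semisimple $\bQ$-algebra whose dimension is the rank of $V$.
\end{definition}

Here is our main theorem.

\begin{theorem} \label{th:main}
Let $V$ be a motivic variation whose motivic CM points are Zariski dense. Then the conclusion of Conjecture \ref{th:conjecture} holds.
\end{theorem}

\begin{corollary}
If the Hodge conjecture holds for the squares of the fibres of $f$, then Conjecture \ref{th:conjecture} holds for every direct summand of the variation $R^if_*\bQ(j)$.
\end{corollary}

Indeed, the projector and all Hodge endomorphisms are then algebraic. We are not aware of an earlier proof of this implication, even under the generalized Riemann hypothesis. The following applications (Section \ref{sec:hypersurfaces}) do not assume the Hodge conjecture.

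\begin{theorem} \label{th:hypersurfaces}
(i) Consider smooth hypersurfaces of degree $d$ in $\bP^{n+1}$, where $n \geq 2$, $d \geq n+2$ and $(n,d) \neq (2,4)$. The motivic CM points for primitive cohomology lie in a proper closed subvariety of the parameter space.

(ii) For each $N \geq 5$, the variation from Example \ref{th:dwork} has only finitely many motivic CM points.
\end{theorem}

One ingredient is very recent, so we single it out.

\begin{theorem}[{Cureton--Thorner \cite[Theorem 1.1]{cureton-thorner}}] \label{th:qrh}
For every number field $L$, the Dedekind zeta function $\zeta_L$ has no zeros with real part $> 31/32$.
\end{theorem}

This extends the result of \cite{openai} for Dirichlet $L$-functions, and the constant has been improved in \cite{liu}. All three are preprints from 2026; the one by Cureton and Thorner comes with a Lean formalization. We quote Theorem \ref{th:qrh} and use it only in Lemma \ref{th:split-primes}. Any constant less than $1$ would do, provided that it is uniform over fields of bounded degree.

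\begin{remark}
Theorem \ref{th:main} is not the whole of Conjecture \ref{th:conjecture}. It says nothing about variations which do not come from geometry, nor about CM points (should they exist) which violate the Hodge conjecture by not being motivic. We also do not compute the exceptional sets in Theorem \ref{th:hypersurfaces}.
\end{remark}

The proof follows the strategy of Pila and Zannier \cite{pila-zannier}. After two background sections, Section \ref{sec:discriminant} attaches a discriminant $\Delta(s)$ to each motivic CM point, and bounds the height of its period point by a power of $\Delta(s)$. For Shimura varieties, the corresponding bound is due to Daw and Orr \cite{daw-orr}. Section \ref{sec:galois} shows that the degree of $s$ is at least a positive power of $\Delta(s)$, for arbitrary Hodge types. The use of small split primes for such purposes goes back to Edixhoven \cite{edixhoven}. Our argument is closest to the Ellenberg--Venkatesh bound for torsion in class groups \cite{ellenberg-venkatesh}, and to the conditional bounds for special points of Shimura varieties in \cite{tsimerman12, ullmo-yafaev}. Section \ref{sec:curves} combines the two estimates with point counting and with the Ax--Schanuel theorem of Bakker and Tsimerman \cite{bakker-tsimerman}. Section \ref{sec:non-density} isolates the non-Hermitian part of the variation as a motive, and completes the proof.

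\section{Background on period maps\label{sec:period}}
Fix a lattice $\Lambda \subset V$, and a polarization $Q$ which is integral on $\Lambda$. We say that $V$ is {\em neat} if its monodromy acts trivially on $\Lambda/3\Lambda$. This can be achieved by a finite \'etale cover, and is preserved under pullback. If $V$ is neat, then the Zariski closure $H$ of the monodromy group is connected, and the local monodromies at infinity are unipotent. Moreover, the level $3$ congruence subgroup of $\Aut(\Lambda,Q)$ acts freely on the period domain.

Write $\Fil_s$ for the Hodge filtration at $s$, which is a point of a flag variety $\Fl$. Write $\|\cdot\|_s$ for the Hodge norm. ``Definable'' always refers to the o-minimal structure $\bR_{\mathrm{an},\exp}$.

\begin{scholium} \label{th:period-facts}
Let $V$ be neat.

(i) The group $H$ is semisimple, and is a normal subgroup of $G$. If there is a CM point, $H$ is the derived group of $G$ \cite[Theorem 1 and Proposition 2]{andre92}. In particular, $\frh = \Lie(H)$ and each of its ideals are subvariations of $\End(V)$. The lift of the period map to the universal cover takes values in a single orbit $\check{D} = H(\bC) \cdot \Fil_s$, which is closed in $\Fl$.

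(ii) The period map factors as a dominant morphism of algebraic varieties, followed by a closed analytic immersion \cite[Theorem 1.1]{bbt}.

(iii) One can cover $S$ by finitely many simply connected definable open sets $U$, with the following two properties. After trivializing $V|U$, the period map $\Phi_U: U \rightarrow \Fl$ is definable. Moreover, there are a constant $c$ and finitely many bases of the $\bQ$-vector space $V(U)$, such that for each $s \in U$, one of those bases $(v_1,\dots,v_n)$ satisfies
\begin{equation} \label{eq:reduced}
\|v_1\|_s \cdots \|v_n\|_s \leq c.
\end{equation}
See \cite[Section 4]{bkt}, where this is part of the proof of Theorems 1.3 and 1.5.

(iv) Let $W \subset S \times \check{D}$ be the graph of the multivalued period map, and $A \subset \check{D}$ an irreducible algebraic subvariety. If $W'$ is an irreducible analytic component of $W \cap (S \times A)$ whose projection to $S$ is Zariski dense, then
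\begin{equation} \label{eq:ax-schanuel}
\dim W' \leq \dim S + \dim A - \dim \check{D}.
\end{equation}
This is a special case of \cite[Theorem 1.1]{bakker-tsimerman}.
\end{scholium}

The sets in (iii) are sectors in normal crossing charts, and definability comes from the nilpotent orbit theorem. The inequality \eqref{eq:reduced} comes from the Hodge norm estimates \cite[Theorem 5.21]{cks}, \cite[Theorem 3.4.1]{kashiwara}. Namely, for each ordering of the boundary coordinates, one takes a rational basis adapted to the corresponding monodromy weight filtrations. Since those filtrations are symmetric, the growth rates of the basis vectors cancel in the product.

\section{Background on motives\label{sec:motives}}
Motivated classes are obtained from algebraic classes by allowing, in addition to the usual operations, the inverses of hard Lefschetz isomorphisms. We need the following properties, for which see \cite[Theorems 0.3--0.5, Sections 2.5 and 4.6]{andre96}. Throughout, $\Qbar \subset \bC$.

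\begin{scholium} \label{th:motive-facts}
(i) Motivated classes are Hodge classes. They include the K\"unneth projectors, and give rise to a semisimple Tannakian category. The motivic Galois group of a motive is reductive, and contains the Mumford--Tate group. The submotives of a tensor construction are the subspaces stable under that group, and the motivated endomorphisms are those which commute with it.

(ii) An automorphism $\sigma$ of $\bC$ maps the motivated classes on a variety $Y$ bijectively to those on $\sigma Y$, compatibly with the \'etale and de Rham realizations. If $Y$ is defined over a number field, each motivated class is defined over a finite extension. Thus, the Galois group acts on the $\bQ$-vector space of such classes through a finite quotient.

(iii) In a smooth projective family over a connected base, a flat section of cohomology which is motivated at one point is motivated at all points.
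\end{scholium}

For varieties over $\ell$-adic fields, the \'etale cohomology is de Rham, and the comparison isomorphism respects cycle classes, cup products and Poincar\'e duality \cite{faltings}. It therefore commutes with Lefschetz operators and their inverses, hence with all motivated correspondences.

If $V$ is a motivic variation, so are its tensor constructions, as one sees by using fibre powers of $X$. In particular, $\End(V)$ is a motivic variation of weight zero. Write $M_s$ for the motivic Galois group of $V_s$.

\begin{lemma} \label{th:motivic-group}
(i) A point $s$ is a motivic CM point if and only if $M_s$ is commutative. In that case, it is also a motivic CM point for every motivic subvariation of $\End(V)$.

(ii) If $V$ is neat, $M_s$ normalizes $H$.
\end{lemma}

\begin{proof}
(i) An algebra $C$ as in Definition \ref{th:motivic} is its own centralizer in $\End(V_s)$, so $M_s \subset C^\times$. Conversely, the centralizer of a commutative reductive group is a product of matrix algebras over number fields, and it contains such a $C$. The last statement follows because the motivic Galois group of a submotive of $\End(V_s)$ is a quotient of $M_s$.

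(ii) By the theorem of the fixed part, the monodromy invariants in the cohomology of a fibre are the image of the cohomology of a smooth compactification of the total space. Hence they form a submotive. Applying this to fibre powers of $X$ shows that $M_s$ preserves the subspace of $H$-invariants in each tensor construction. Since $H$ is reductive, it is the pointwise stabilizer of those subspaces \cite[Proposition 3.1]{deligne82}.
\end{proof}

Suppose that $S$ and $f$ are defined over $\Qbar$. Choose a number field $k$ of definition for them, so large that $S$ has a $k$-point at which the projector defining $V$ is Galois-invariant. We then say that $V$ is defined over $k$. The projector, being flat, is invariant under the whole arithmetic fundamental group, and its de Rham realization is defined over $k$. So the vector bundle underlying $V$, its connection and its Hodge filtration are all defined over $k$. We take $\Lambda$ to be the intersection of $V$ with the image of integral cohomology, so that $\Lambda \otimes \widehat{\bZ}$ is an \'etale local system on $S_k$. By Scholium \ref{th:motive-facts}(ii),
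\begin{equation} \label{eq:aut-stable}
\text{the set of motivic CM points is stable under $\Aut(\bC/k)$.}
\end{equation}

\section{The discriminant of a CM point\label{sec:discriminant}}

\begin{convention} \label{th:convention}
In Sections \ref{sec:discriminant}--\ref{sec:curves}, $V$ is a neat motivic variation of weight zero and rank $n$, defined over a number field $k$. All constants, including those implied by $\ll$ and $\gg$, may depend on $V$ and on fixed auxiliary choices, but not on the point $s$.
\end{convention}

\subsection{The endomorphism order}
Let $s$ be a motivic CM point, and $C \subset \End(V_s)$ an algebra as in Definition \ref{th:motivic}. Let $\theta$ be the endomorphism of $V_s \otimes \bC$ which acts by $a$ on the part of type $(a,-a)$. It commutes with $C$ and has integer eigenvalues, so it lies in $C \otimes \Qbar$. Its Galois conjugates generate an algebra of the form $E \otimes \Qbar$, where $E \subset C$ is a $\bQ$-subalgebra which is independent of the choice of $C$. Set
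\begin{equation}
R = E \cap \End(\Lambda_s), \qquad \Delta(s) = |\disc(R)|.
\end{equation}
For each homomorphism $\tau: E \rightarrow \Qbar$, the element $\theta$ acts on the eigenspace $V_\tau$ by an integer $a(\tau)$. Its conjugate by $g \in \Gal(\Qbar/\bQ)$ acts there by $a(g^{-1}\tau)$. Hence, by definition of $E$,
\begin{equation} \label{eq:separate}
a(g\tau) = a(g\tau') \text{ for all $g$} \quad \Longrightarrow \quad \tau = \tau'.
\end{equation}

\begin{lemma} \label{th:basic}
(i) We have $a(g\bar\tau) = -a(g\tau)$ for all $g$ and $\tau$.

(ii) The operator norm of $x \in E$, with respect to $\|\cdot\|_s$, is $\|x\| = \max_\tau |\tau x|$.

(iii) If $s \in S(\Qbar)$ and $\sigma \in \Gal(\Qbar/k)$, then $\Delta(\sigma s) = \Delta(s)$.
\end{lemma}

\begin{proof}
The operator $\theta$ is skew for $Q$. Since $Q$ is rational, the same is true for its conjugates. So $Q(V_\tau,V_{\tau'}) \neq 0$ implies that $a(g\tau') = -a(g\tau)$ for all $g$. Positivity of the polarization gives $Q(V_\tau,V_{\bar\tau}) \neq 0$, which proves (i). By \eqref{eq:separate}, $V_\tau$ pairs trivially with every eigenspace other than $V_{\bar\tau}$. The eigenspaces are therefore orthogonal for the Hodge metric, and (ii) follows.

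For (iii), use $\sigma$ to identify $C$ with an algebra of motivated endomorphisms of $V_{\sigma s}$. The induced map on de Rham realizations is $\sigma$-semilinear, and respects the Hodge filtrations. Hence it takes the element $\theta \in C \otimes \Qbar$ for $s$ to the one for $\sigma s$, and the two algebras $E$ agree. The order $R$ consists of the elements of $E$ which preserve $\Lambda_s \otimes \widehat{\bZ}$, and that lattice is also transported by $\sigma$.
\end{proof}

\subsection{Heights}
Fix a set $U$ as in Scholium \ref{th:period-facts}(iii), and a finite cover of $\Fl$ by affine coordinate charts defined over $\bQ$. Heights are absolute and multiplicative.

\begin{lemma} \label{th:height}
There is a constant $\kappa$ such that for each motivic CM point $s \in U$, the coordinates of $\Phi_U(s)$ are algebraic numbers of degree $\leq n!$ and height $\ll \Delta(s)^\kappa$.
\end{lemma}

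\begin{proof}
Write $\Delta = \Delta(s)$. The lattice $R \subset E \otimes \bR$ has covolume $\ll \Delta^{1/2}$, and its nonzero elements satisfy $\|x\| \geq 1$. By Minkowski's second theorem, it contains a $\bQ$-basis of $E$ whose elements have norm $\ll \Delta^{1/2}$. Some linear combination of those, with bounded integer coefficients, separates the homomorphisms $\tau$. We thus get
\begin{equation}
x \in R, \qquad \bQ[x] = E, \qquad \|x\| \ll \Delta^{1/2}.
\end{equation}

Next, we show that $\Lambda_s$ has no very short vectors. Take a nonzero $v \in \Lambda_s$. The subspace $Ev$ is a Hodge substructure, because $\theta \in E \otimes \bC$. Hence $Q$ is nondegenerate on it, and $Q(v,x^jv)$ is a nonzero integer for some $0 \leq j < n$. It follows that
\begin{equation} \label{eq:no-short}
1 \leq \|x\|^j \, \|v\|_s^2 \ll \Delta^{n/2}\, \|v\|_s^2.
\end{equation}

Take a basis satisfying \eqref{eq:reduced}. We may assume that all the bases under consideration have been rescaled to lie in $\Lambda$. By \eqref{eq:reduced} and \eqref{eq:no-short}, $\|v_i\|_s \ll \Delta^{n^2/4}$ for all $i$. So the integers $Q(v_i,xv_j)$ are $\ll \Delta^{(n^2+1)/2}$. Only finitely many bases occur. Therefore, in a fixed basis of $\Lambda$, the matrix of $x$ has integer entries which obey a bound of the same form. Finally, the Hodge filtration is given by
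\begin{equation}
\Fil_s^{\,b} = \ker \prod_{a(\tau) \geq b} (x - \tau x).
\end{equation}
The entries of these matrices lie in the splitting field of $E$, and their heights are bounded by a power of $\Delta$. Cramer's rule completes the argument.
\end{proof}

\section{Galois orbits\label{sec:galois}}
The aim of this section is the following bound.

\begin{theorem} \label{th:orbits}
There is a $\delta > 0$ such that every motivic CM point $s \in S(\Qbar)$ satisfies
\begin{equation}
[k(s):k] \gg \Delta(s)^\delta.
\end{equation}
\end{theorem}

Fix such a point, and write $\Delta = \Delta(s)$. Let $L \subset \Qbar$ be the splitting field of $E$, which is Galois over $\bQ$ of degree $\leq n!$. The Hodge type determines a homomorphism of $\bQ$-tori $r: L^\times \rightarrow E^\times$, the reflex norm, by
\begin{equation} \label{eq:reflex}
\tau(r(y)) = \prod_{g \in \Gal(L/\bQ)} g(y)^{a(g^{-1}\tau)}.
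\end{equation}
Lemma \ref{th:basic}(i) says that the complex conjugate of \eqref{eq:reflex} is its inverse. Thus
\begin{equation} \label{eq:unitary}
|\tau(r(y))| = 1 \quad \text{for all $y \in L^\times$.}
\end{equation}

\begin{example}
Suppose that $E = L$ is imaginary quadratic, and that the Hodge types are $(a,-a)$ and $(-a,a)$. Then $r(y) = (y/\bar{y})^{\pm a}$, which acts on the class group as multiplication by $\pm 2a$. The image of that map can only be shown to be large if one controls the $2a$-torsion. This is why Siegel's lower bound for class numbers is not enough for our purposes.
\end{example}

\subsection{Split primes}
The next statement is a routine consequence of Theorem \ref{th:qrh}; see \cite{fsw} for related applications.

\begin{lemma} \label{th:split-primes}
Fix $\eta > 0$. If $\Delta$ is sufficiently large, there are at least $\Delta^{\eta/2}$ primes $p \leq \Delta^\eta$ which split completely in $L$ and do not divide $\Delta$.
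\end{lemma}

\begin{proof}
The field $L$ has bounded degree, and is unramified outside $\Delta$. Hence $\log |\disc(L)| \ll \log \Delta$. By the standard partial fraction expansion and zero count \cite[Lemmas 5.4 and 5.6]{lagarias-odlyzko}, Theorem \ref{th:qrh} gives
\begin{equation}
\frac{\zeta_L'}{\zeta_L}\Big(\frac{63}{64} + it\Big) \ll \log \Delta + \log(|t|+2).
\end{equation}
Set $Y = \Delta^\eta$. Integrate $-(\zeta_L'/\zeta_L)(z)\, Y^z/(z(z+1))$ along a vertical line to the right of $1$, and move the contour to real part $63/64$. The outcome is
\begin{equation} \label{eq:prime-sum}
\sum_{\Nm \mathfrak{p}^j \leq Y} (\log \Nm \mathfrak{p}) \Big(1 - \frac{\Nm \mathfrak{p}^j}{Y}\Big) = \frac{Y}{2} + O(Y^{63/64} \log \Delta).
\end{equation}
The terms where $\Nm \mathfrak{p}^j$ is not a prime number contribute $O(Y^{1/2}\log Y)$. Those where $\mathfrak{p}$ divides $\Delta$ contribute $O(\log \Delta \log Y)$. All remaining terms lie over primes of the desired kind, and each such prime contributes $O(\log Y)$. Hence there are $\gg Y/\log Y$ of them.
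\end{proof}

\subsection{Reciprocity}
The Galois group of $k(s)$ acts on the motivated endomorphisms of $V_s$ through a finite subgroup of $\mathit{GL}_{n^2}(\bQ)$, and such subgroups have bounded order. We can therefore choose a number field $F$ which contains $k(s)$ and $L$, over which all those endomorphisms are defined, and such that
\begin{equation} \label{eq:f-degree}
[F:\bQ] \ll [k(s):k].
\end{equation}
The action of $\Gal(\Qbar/F)$ on $V_s \otimes \bQ_\ell$ commutes with $C$, so it is abelian. Using the Artin map (normalized by geometric Frobenius elements), we view it as a homomorphism on ideles,
\begin{equation}
\rho_\ell: \bA_F^\times \longrightarrow (C \otimes \bQ_\ell)^\times.
\end{equation}
We do not assume that the $\rho_\ell$ form a compatible system with coefficients in $C$. Taking a fixed power makes that unnecessary.

\begin{lemma} \label{th:reciprocity}
There is an integer $m \geq 1$, independent of $s$, with the following property. There is a homomorphism $\Psi: \bA_F^\times \rightarrow E^\times$ such that $|\tau \Psi(x)| = 1$ for all $\tau$ and $x$, and
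\begin{equation} \label{eq:reciprocity}
\rho_\ell(x)^m = \Psi(x)\, r(\Nm_{F/L} x_\ell)^{-m} \quad \text{for all $\ell$ and $x$.}
\end{equation}
Here, $x_\ell \in (F \otimes \bQ_\ell)^\times$ is the component of $x$ above $\ell$.
\end{lemma}

\begin{proof}
Take $\tau: C \rightarrow \Qbar$ and an embedding $\iota: \Qbar \rightarrow \Qbar_\ell$. We use the same letter for the restriction of $\tau$ to $E$. The character $\iota\tau \circ \rho_\ell$ is de Rham above $\ell$, and unramified almost everywhere. The comparison isomorphism is $C$-linear, as explained in Section \ref{sec:motives}. Hence, for $g \in \Gal(\Qbar/\bQ)$, the Hodge filtration of this character at the embedding $\iota g|F$ jumps in degree $a(g^{-1}\tau)$.

By the theorem of Tate and Serre \cite[Chapter III, Section 2 and Appendix]{serre}, our character comes from an algebraic Hecke character with those exponents. In view of \eqref{eq:reflex}, this means that there is a homomorphism $\psi_{\iota,\tau}: \bA_F^\times \rightarrow \Qbar^\times$ with open kernel, such that
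\begin{align}
\label{eq:avatar}
& \iota\tau(\rho_\ell(x)) = \iota(\psi_{\iota,\tau}(x)) \cdot \iota\tau\big(r(\Nm_{F/L} x_\ell)\big)^{-1}, \\
\label{eq:principal}
& \psi_{\iota,\tau}(\beta) = \tau\big(r(\Nm_{F/L}\beta)\big) \quad \text{for $\beta \in F^\times$.}
\end{align}
Let $b$ be the rank of $R^if_*\bQ$. For almost all places $v$, the value of $\psi_{\iota,\tau}$ at a uniformizer at $v$ is an eigenvalue of Frobenius on $H^i(X_s)(j)$. The characteristic polynomial of Frobenius has rational coefficients \cite{deligne74}, so this value has degree $\leq b$ over $\bQ$.

Now fix $\tau_0: E \rightarrow \Qbar$. Consider all the characters $g \circ \psi_{\iota,\tau}$, where $\ell$, $\iota$, $\tau$ and $g$ vary subject to $g\tau|E = \tau_0$. By \eqref{eq:principal}, they agree on $F^\times$. The quotient of any two is therefore a character of a finite ray class group. Every ray class contains infinitely many primes, so all values of that quotient are roots of unity of degree $\leq b^2$. Let $m$ be a common multiple of the orders of all such roots of unity. Then the characters under consideration have the same $m$-th power, which we denote by $\Psi_{\tau_0}$.

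By construction, $g \circ \Psi_{\tau_0} = \Psi_{g\tau_0}$. So the $\Psi_{\tau_0}$ are the components of a single homomorphism $\Psi$ with values in $E^\times$. The $m$-th powers of the identities \eqref{eq:avatar} are the components of \eqref{eq:reciprocity}. Finally, $|\tau\Psi|$ has open kernel, and is trivial on $F^\times$ by \eqref{eq:unitary} and \eqref{eq:principal}. It thus factors through a finite group, and must be trivial.
\end{proof}

\subsection{The lower bound}
The idea is that a small Galois orbit would produce a relation between two small split primes, and from it an impossibly small generator of $E$.

\begin{proof}[Proof of Theorem \ref{th:orbits}]
Let $w \geq 1$ be an integer which bounds $|a|$ for all Hodge types $(a,-a)$ of $V$. Set
\begin{equation}
\eta = \frac{1}{4mwn^2}.
\end{equation}
We may assume that $\Delta$ is large. Let $\cP$ be the set of primes from Lemma \ref{th:split-primes}. For each $p \in \cP$, choose an embedding $\iota_p: \Qbar \rightarrow \Qbar_p$. Let $\varpi_p \in \bA_L^\times$ be the idele which is $p$ at the place induced by $\iota_p$, and $1$ elsewhere. Since $p$ splits completely, \eqref{eq:reflex} gives
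\begin{equation} \label{eq:r-of-pi}
\iota_p\tau(r(\varpi_p)) = p^{a(\tau)}.
\end{equation}
Since moreover $p$ does not divide $\Delta$, the maps $\iota_p\tau$ identify $R \otimes \bZ_p$ with $\prod_\tau \bZ_p$.

We claim that the $\varpi_p$ have distinct images in the group
\begin{equation} \label{eq:norm-group}
\bA_L^\times / L^\times \Nm_{F/L}(\bA_F^\times).
\end{equation}
Suppose on the contrary that $\varpi_p/\varpi_{p'} = \beta \Nm_{F/L}(x)$, where $p \neq p'$ and $\beta \in L^\times$. Set
\begin{equation}
\gamma = \Psi(x)\, r(\beta)^m \in E^\times.
\end{equation}
By \eqref{eq:unitary} and Lemma \ref{th:reciprocity}, $|\tau\gamma| = 1$ for all $\tau$. By \eqref{eq:reciprocity}, $\rho_\ell(x)^m$ lies in $E \otimes \bQ_\ell$. It is also an automorphism of $\Lambda_s \otimes \bZ_\ell$, hence a unit of $R \otimes \bZ_\ell$. So \eqref{eq:reciprocity} says that
\begin{equation} \label{eq:gamma-local}
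\gamma \in r\big((\varpi_p/\varpi_{p'})_\ell\big)^m \, (R \otimes \bZ_\ell)^\times \quad \text{for all $\ell$.}
\end{equation}

This has two consequences. First, \eqref{eq:r-of-pi} shows that $\iota_p\tau(\gamma)$ has valuation $m\,a(\tau)$. If $\tau\gamma = \tau'\gamma$, then $g\tau\gamma = g\tau'\gamma$ for all $g$, hence $a(g\tau) = a(g\tau')$ for all $g$, hence $\tau = \tau'$ by \eqref{eq:separate}. In other words, $\gamma$ generates $E$. Second, \eqref{eq:r-of-pi} and \eqref{eq:gamma-local} show that
\begin{equation}
y = (pp')^{mw}\gamma \in R.
\end{equation}
Thus $\bZ[y]$ has finite index in $R$, and $|\tau y| \leq \Delta^{2mw\eta}$ for all $\tau$. It follows that
\begin{equation}
\Delta \leq |\disc(\bZ[y])| = \prod_{\tau \neq \tau'} |\tau y - \tau' y| \leq \big(2\Delta^{2mw\eta}\big)^{n^2} = 2^{n^2}\Delta^{1/2}.
\end{equation}
This is false for large $\Delta$, which proves the claim.

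By class field theory, the order of \eqref{eq:norm-group} is at most $[F:L]$. So $[F:L] \geq |\cP| \geq \Delta^{\eta/2}$, and \eqref{eq:f-degree} gives the theorem with $\delta = \eta/2$.
\end{proof}

\section{Algebraic curves in the period image\label{sec:curves}}
In addition to Convention \ref{th:convention}, we assume in this section that the period map is an immersion. For $s \in S$, parallel transport defines a local period map from a neighbourhood of $s$ to the flag variety of $V_s \otimes \bC$. Its image is a smooth analytic germ at $\Fil_s$, which we denote by $\cY_s$. We say that $\cY_s$ {\em contains an algebraic curve} if there is a nonconstant holomorphic germ $(\bC,0) \rightarrow (\cY_s,\Fil_s)$ whose image lies in an algebraic curve. Let $Z \subset S$ be the set of points with that property.

\subsection{Geometry}
The first step is a statement of Ax--Lindemann type.

\begin{lemma} \label{th:lindemann}
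Let $s \in Z$. Then there is a nontrivial connected semisimple $\bQ$-subgroup $N \subset H$ with the following properties.

(i) The orbit $N(\bC) \cdot \Fil_s$ has positive dimension, and its germ at $\Fil_s$ lies in $\cY_s$.

(ii) $\Lie(N)$ is a Hermitian Hodge substructure of $\End(V_s)$.

(iii) If the Mumford--Tate group at $s$ is $G$, then $N$ is normal in $G$.
\end{lemma}

\begin{proof}
The given curve in $\cY_s$ corresponds to a nonconstant germ $c: (\bC,0) \rightarrow (S,s)$. Let $Y \subset S$ be the Zariski closure of its image, which is irreducible. Take a resolution $Y' \rightarrow Y$. By properness, $c$ lifts to a germ $c'$ in $Y'$. Let $N$ be the Zariski closure of the monodromy of $Y'$, based at $c'(0)$.

Apply Scholium \ref{th:period-facts}(i) to $Y'$. It shows that $N$ is connected and semisimple, that $\Lie(N)$ is a Hodge substructure, and that the lifted period map of $Y'$ takes values in the closed orbit $\check{D}_N = N(\bC) \cdot \Fil_s$. It also gives (iii), since in that case $G$ is the generic Mumford--Tate group of $Y'$.

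Let $A$ be the irreducible algebraic curve which contains the periods along $c$. Then $A \subset \check{D}_N$. Apply Scholium \ref{th:period-facts}(iv) to $Y'$, with $W'$ a component which contains the graph of the period map along $c'$. This component has positive dimension and Zariski dense projection, so \eqref{eq:ax-schanuel} yields
\begin{equation}
\dim \check{D}_N \leq \dim Y.
\end{equation}
On the other hand, the period map of $Y'$ is generically an immersion. So the dimensions are equal, and every neighbourhood of $c'(0)$ maps onto a set with nonempty interior in $\check{D}_N$. Hence the analytic germ $\check{D}_N \cap \cY_s$ has full dimension in the smooth germ $(\check{D}_N,\Fil_s)$, and must be all of it. That proves (i).

The tangent space of $\check{D}_N$ at $\Fil_s$ is the quotient of $\Lie(N)_\bC$ by the zeroth step of its Hodge filtration. By (i) and Griffiths transversality, that quotient has only the type $(-1,1)$. Hodge symmetry then gives (ii).
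\end{proof}

The next statement allows us to pass from CM points to very general points. Arguments of a similar differential-algebraic kind appear in \cite{baldi-urbanik}.

\begin{lemma} \label{th:constructible}
The set $Z$ is Zariski constructible, and defined over $k$.
\end{lemma}

\begin{proof}
We first note that $s \in Z$ if and only if there is a nilpotent $\xi \in \End(V_s \otimes \bC)$, which does not preserve $\Fil_s$, and such that
\begin{equation} \label{eq:exp-curve}
\exp(t\xi) \cdot \Fil_s \in \cY_s \quad \text{for small $t$.}
\end{equation}
This condition is sufficient, since the curve is algebraic and nonconstant. It is necessary by Lemma \ref{th:lindemann}: take any nonzero $\xi \in \Lie(N)_\bC$ of type $(-1,1)$.

Now work Zariski-locally over $k$. Choose \'etale coordinates on $S$, and a frame of the de Rham bundle adapted to the Hodge filtration. The frame gives affine coordinates on the flag variety, centred at $\Fil_s$. The Taylor coefficients of the local period map at $s$ are polynomials in the entries of the connection matrices and their derivatives, hence regular functions of $s$. On the open set where a given maximal minor of its Jacobian is invertible, $\cY_s$ is the graph of a power series whose coefficients are again regular in $s$. The Taylor coefficients of $t \mapsto \exp(t\xi) \cdot \Fil_s$ are regular in $(s,\xi)$.

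So \eqref{eq:exp-curve} amounts to the vanishing of a sequence of regular functions of $(s,\xi)$, all defined over $k$. The pairs $(s,\xi)$ under consideration therefore form a locally closed set. Its projection $Z$ is constructible by Chevalley's theorem.
\end{proof}

\subsection{Counting}
For a subset $T$ of a real affine space, let $T^{\mathrm{alg}}$ be the union of its connected semialgebraic subsets of positive dimension. We use the following form of the Pila--Wilkie theorem \cite[Theorem 1.6]{pila}. If $T$ is definable and $\epsilon > 0$, the number of points of $T \setminus T^{\mathrm{alg}}$ whose coordinates have degree $\leq d$ and height $\leq B$ is $O_{T,d,\epsilon}(B^\epsilon)$.

\begin{prop} \label{th:counting}
All but finitely many motivic CM points lie in $Z$.
\end{prop}

\begin{proof}
The fibres of each $\Phi_U$ are discrete and definable, hence finite. By Lemma \ref{th:height} and Northcott's theorem, there are only finitely many motivic CM points with a given bound on $\Delta(s)$. In particular, the set of all motivic CM points is countable. By \eqref{eq:aut-stable} it is contained in $S(\Qbar)$, because a transcendental point has uncountably many conjugates.

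By definable choice and cell decomposition, we can partition each $U$ into finitely many definable subsets $U_\alpha$, such that $\Phi_U$ maps $U_\alpha$ homeomorphically onto a subset $T_\alpha$ of one of the affine charts of $\Fl$. We regard the charts as real affine spaces.

We claim that if $s \in U_\alpha$ and $\Phi_U(s) \in T_\alpha^{\mathrm{alg}}$, then $s \in Z$. By the Nash curve selection lemma \cite[Proposition 8.1.13]{bcr}, there is a nonconstant real analytic semialgebraic arc which starts at $\Phi_U(s)$ and lies in $T_\alpha$ for small positive values of the parameter. Since the inverse of $\Phi_U|U_\alpha$ is continuous, an initial segment of that arc lies in $\cY_s$. The complex coordinates of the arc extend to holomorphic algebraic functions of the parameter. By the identity theorem, the extension still takes values in $\cY_s$. This proves the claim.

Let $s$ be a motivic CM point outside $Z$. Its $[k(s):k]$ Galois conjugates are motivic CM points with the same discriminant, by Lemma \ref{th:basic}(iii). They lie outside $Z$, by Lemma \ref{th:constructible}. So each of them gives a point of some $T_\alpha \setminus T_\alpha^{\mathrm{alg}}$, and for fixed $\alpha$ these points are distinct. By Lemma \ref{th:height}, their real coordinates have bounded degree, and height bounded by a fixed power of $\Delta(s)$ times a constant. Apply the counting theorem with a sufficiently small $\epsilon$, and combine it with Theorem \ref{th:orbits}:
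\begin{equation}
\Delta(s)^\delta \ll [k(s):k] \ll \Delta(s)^{\delta/2}.
\end{equation}
Hence $\Delta(s)$ is bounded, which leaves finitely many possibilities for $s$.
\end{proof}

\section{Non-density\label{sec:non-density}}

\subsection{The purely non-Hermitian case}
We now drop the assumption that the period map is an immersion. Ideals of $\frh$ are always taken over $\bQ$, unless stated otherwise.

\begin{prop} \label{th:non-hermitian}
Let $V$ be a neat motivic variation of weight zero, defined over a number field. Suppose that $\frh \neq 0$, and that no nonzero ideal of $\frh$ is Hermitian. Then the motivic CM points are not Zariski dense.
\end{prop}

\begin{proof}
Suppose that they are dense. Since the monodromy is infinite, the period map is not constant. Take the factorization from Scholium \ref{th:period-facts}(ii), and its generic Stein factorization. This yields a dense Zariski open subset $S^\circ \subset S$ and a smooth surjective morphism
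\begin{equation}
q: S^\circ \longrightarrow B,
\end{equation}
defined over $\bC$ and with connected fibres. The period map factors through $q$, and has rank $\dim B > 0$ on $S^\circ$.

By neatness, $V$ has trivial monodromy along each fibre of $q$. So by Scholium \ref{th:motive-facts}(iii), a fibre which contains one motivic CM point consists entirely of such points. The points of $B$ with that property are Zariski dense.

Choose a smooth irreducible locally closed subvariety $S' \subset S$ of dimension $\dim B$, defined over $\Qbar$, which is transverse to a fibre of $q$ at some point. A general linear section through an algebraic point of $S^\circ$ will do. The derivative of the period map is determined by the connection and the Hodge filtration, hence is defined over $\Qbar$. We can therefore shrink $S'$, over $\Qbar$, so that its period map is an immersion. Because $S' \cap S^\circ \rightarrow B$ is dominant, the motivic CM points are Zariski dense in $S'$. For the same reason, the Mumford--Tate group at a very general point of $S'$ is still $G$.

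Apply Section \ref{sec:curves} to $V|S'$. By Proposition \ref{th:counting} and Lemma \ref{th:constructible}, the set $Z$ is Zariski dense and constructible, so it contains a dense open subset of $S'$. In particular, it contains a point with Mumford--Tate group $G$. At that point, Lemma \ref{th:lindemann} provides a nontrivial normal subgroup $N \subset G$ with Hermitian Lie algebra. This subgroup lies in the algebraic monodromy group of $S'$, hence in $H$. Then $\Lie(N)$ is a nonzero Hermitian ideal of $\frh$, which is a contradiction.
\end{proof}

\subsection{Splitting off the non-Hermitian part}
Let $V$ be a neat motivic variation of any weight. Write $\frn \subset \frh$ for the sum of the simple ideals which are not Hermitian. This is a subvariation of $\End(V)$. Motivic Galois groups are not known to be connected, and could in principle permute the simple ideals of $\frh$. Hence, the following needs an argument.

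\begin{lemma} \label{th:submotive}
If $V$ has a motivic CM point, then $\frn$ is a motivic subvariation of $\End(V)$.
\end{lemma}

\begin{proof}
Let $s$ be such a point, with its algebra $C$. Let $\theta \in C \otimes \Qbar$ be the operator which acts by $a$ on the part of type $(a,b)$. It normalizes $\frh_s \otimes \Qbar$, and so do its Galois conjugates $g\theta$. Being derivations, they preserve each simple ideal $\mathfrak{a} \subset \frh_s \otimes \Qbar$.

The eigenvalues of $\operatorname{ad}(g\theta)$ on $\mathfrak{a}$ are those of $\operatorname{ad}(\theta)$ on $g^{-1}\mathfrak{a}$. Therefore, $\mathfrak{a} \subset \frn_s \otimes \Qbar$ if and only if some $\operatorname{ad}(g\theta)$ has an eigenvalue of absolute value $\geq 2$ on $\mathfrak{a}$. By Lemma \ref{th:motivic-group}(ii), $M_s(\Qbar)$ permutes the ideals $\mathfrak{a}$. It commutes with all the $g\theta$, because $M_s \subset C^\times$. Hence it preserves $\frn_s \otimes \Qbar$.

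The trace form of $\End(V)$ is nondegenerate on the semisimple subalgebra $\frn$. The orthogonal projector onto $\frn$ is flat, and it commutes with $M_s$, so it is motivated at $s$. By Scholium \ref{th:motive-facts}(iii), it is motivated everywhere.
\end{proof}

\subsection{Conclusion}
It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{th:main}]
We first show that $\Lie(G)$ is Hermitian, assuming that $S$ and $f$ are defined over $\Qbar$. After a finite \'etale cover, $V$ is neat. Suppose that $\frn \neq 0$. By Lemma \ref{th:submotive}, $\frn$ is a motivic variation of weight zero, which is neat after a further cover. Its motivic CM points are Zariski dense, by Lemma \ref{th:motivic-group}(i). The Lie algebra of its algebraic monodromy group is $\operatorname{ad}(\frn) \cong \frn$, which has no nonzero Hermitian ideal. That contradicts Proposition \ref{th:non-hermitian}. So $\frh$ is Hermitian. Since there is a CM point, $\Lie(G)$ is the sum of $\frh$ and a centre of type $(0,0)$, by Scholium \ref{th:period-facts}(i).

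Now let $S$ be arbitrary, and fix a point $s_0 \in S$. The data $(S,f,s_0)$, and the motivated projector at $s_0$, are defined over a finitely generated $\Qbar$-subalgebra of $\bC$. Spreading them out gives a morphism $S^+ \rightarrow P$ of smooth irreducible $\Qbar$-varieties, with a section, and a smooth projective family over $S^+$. The original family is the fibre over a $\Qbar$-generic point of $P(\bC)$. After shrinking $P$, the map $S^+(\bC) \rightarrow P(\bC)$ is a topological fibration, and the projector at $s_0$ extends to a flat section along the section. The fundamental group of $S^+$ is generated by those of the fibre and of the section. Hence the projector extends over $S^+$, where it defines a motivic variation by Scholium \ref{th:motive-facts}(iii).

By \eqref{eq:aut-stable}, the Zariski closure of the motivic CM points in $S^+$ is defined over $\Qbar$. It contains $S$, so it is all of $S^+$. By the first paragraph, the generic Mumford--Tate group of $S^+$ has Hermitian Lie algebra. That Lie algebra contains $\Lie(G)$, which is therefore Hermitian as well.

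We now know that the target of \eqref{eq:period-map} is a connected Shimura variety. The period map is algebraic by Borel's theorem, and takes CM points to special points. By \cite{pst}, an irreducible subvariety of a Shimura variety with Zariski dense special points is a special subvariety. So the closure of the image is special. It contains a point with Mumford--Tate group $G$, and hence is the whole of $\Gamma \backslash D$.
\end{proof}

\section{Hypersurfaces\label{sec:hypersurfaces}}
To apply Theorem \ref{th:main}, it is enough to find an element of $\frh_\bC$ of type $(a,-a)$ with $a \geq 2$. Suppose that $V$ has weight $n$, and that its connected algebraic monodromy group is the full symplectic or special orthogonal group of the polarization. Then
\begin{equation} \label{eq:adjoint}
\frh \cong \begin{cases} (\mathrm{Sym}^2 V)(n) & \text{if $n$ is odd,} \\ (\wedge^2 V)(n) & \text{if $n$ is even.} \end{cases}
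\end{equation}

\begin{proof}[Proof of Theorem \ref{th:hypersurfaces}]
In both cases, $V$ is cut out by an algebraic projector. The assumption on monodromy holds by \cite{beauville} in case (i), and by \cite[Theorem 8.6]{katz} in case (ii), where $n = N-2 \geq 3$. In both cases, there is a nonzero class $\omega$ of type $(n,0)$.

If $n$ is odd, then $n \geq 3$, and $\omega^2$ has type $(n,-n)$ in \eqref{eq:adjoint}. If $n \geq 4$ is even, $V$ has a nonzero class $\alpha$ of type $(n/2,n/2)$, and $\omega \wedge \alpha$ has type $(n/2,-n/2)$. The remaining case is that of surfaces of degree $d \geq 5$. These carry two linearly independent holomorphic two-forms, whose exterior product in \eqref{eq:adjoint} has type $(2,-2)$.

So $\Lie(G)$ is never Hermitian, and the motivic CM points are not Zariski dense. In case (ii) the base is a curve, which means that there are finitely many of them.
\end{proof}

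\end{document}
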